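\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qe}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title[Twisted Scherk towers and the topological Bernstein problem]{Twisted Scherk towers and contractible minimal hypersurfaces with Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge4$, we construct infinitely many non-flat, properly embedded minimal hypersurfaces in $\R^{n+1}$ which are diffeomorphic to $\R^n$ and have Euclidean volume growth and quadratic curvature decay. Hence the topological form of the Bernstein theorem, which holds in $\R^3$, fails from $\R^5$ on. Under the curvature decay condition this range of dimensions is sharp. The examples desingularize the union of a hyperplane and a rotational minimal hypersurface $S^1\times\R^{n-1}$ by a Scherk tower which is invariant under a circle of screw motions. This symmetry keeps the tower from creating handles.
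\end{abstract}
\maketitle

\section{Introduction}
A central theme in minimal surface theory is to decide which global hypotheses force a complete minimal hypersurface $\Sigma^n\subset\R^{n+1}$ to be a hyperplane. Entire minimal graphs are flat for $n\le7$, by work of Bernstein, De Giorgi \cite{DG}, Almgren \cite{Alm} and Simons \cite{Sim}. Bombieri-De Giorgi-Giusti \cite{BDG} found non-flat ones for $n\ge8$.

An entire minimal graph is diffeomorphic to $\R^n$ and has \emph{Euclidean volume growth}, that is, $\mathcal H^n(\Sigma\cap B_r)\le Cr^n$ for all $r$. For embedded surfaces in $\R^3$, these two properties already imply flatness. This follows from the curvature estimate of Schoen-Simon \cite{SS} for embedded minimal disks of bounded area. The helicoid shows that the growth condition is needed. The \emph{topological Bernstein problem} asks what happens in higher dimensions.

\begin{qe}\label{q}
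Let $\Sigma^n\subset\R^{n+1}$ be a smooth, properly embedded minimal hypersurface which is diffeomorphic to $\R^n$ and has Euclidean volume growth. Must $\Sigma$ be a hyperplane?
\end{qe}

The graphs of \cite{BDG} give a negative answer for $n\ge8$. To our knowledge the question has been open for $3\le n\le7$. One may ask in addition for \emph{quadratic curvature decay}, $|A|\le C/(1+|X|)$, which makes the tangent cones at infinity smooth away from the origin. No non-flat entire graph has this property, since its tangent cones are singular along a line \cite{DG}. We are not aware of a published counterexample with quadratic curvature decay in any dimension.

Question \ref{q} is a Euclidean counterpart of Chern's spherical Bernstein problem. Non-equatorial embedded minimal hyperspheres were found by Hsiang \cite{Hs} in low dimensions, by Tomter \cite{To} in even dimensions, and recently by Qin-Wang-Zhou \cite{QWZ} in the remaining odd dimensions (see Wang-Wang-Zhou \cite{WWZ} for a min-max construction in $\mathbb S^4$). The cones over them are homeomorphic to Euclidean space, but they are singular. For $n\le6$, area minimization cannot produce a smooth complete hypersurface asymptotic to such a cone, because complete minimizers are flat. In these dimensions one has to control the topology of an unstable hypersurface.

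A related construction appears in the work of Ko \cite{Ko}, which develops a proposal of Pitts and Rubinstein. Ko resolves the union of an equator and a rotational hypersurface of $\mathbb S^{n+1}$ under the product of a rotation group and a dihedral group. The axes of the half-turns are forced to lie in the resolved hypersurface, and its topology is read from the orbit space. The order of the dihedral group then governs the first Betti number. We resolve an analogous union in Euclidean space, with a circle of screw motions in place of the cyclic part of the dihedral group. The resolution then becomes topologically trivial.

\subsection{Main Results}
Let $n\ge4$, and write the points of $\R^{n+1}=\C\times\R^{n-2}\times\R$ as $X=(z,\xi,X_{n+1})$, where $\xi=(w,y)\in\C\times\R^{n-4}$. Let $E=\{X_{n+1}=0\}$. Let $N\cong S^1\times\R^{n-1}$ be the $O(2)\times O(n-1)$-invariant minimal hypersurface through the unit circle of the $z$-plane (Lemma \ref{profile}). We write $\Theta$ for the density at infinity.

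\begin{thm}\label{main}
For every $n\ge4$ and every sufficiently large even integer $m$, there is a smooth, properly embedded minimal hypersurface $\Sigma_m\subset\R^{n+1}$ such that:
\begin{enumerate}
\item $\Sigma_m$ is diffeomorphic to $\R^n$;
\item $\Sigma_m$ has Euclidean volume growth, and $\Theta(\Sigma_m)\to1+\Theta(N)$ as $m\to\infty$;
\item $cm\le\limsup_{|X|\to\infty}|X||A|\le Cm$, where $c,C>0$ depend only on $n$;
\item $\Sigma_m$ is invariant under $(z,w)\mapsto(e^{i\alpha}z,e^{im\alpha}w)$ for all $\alpha$, and $\Sigma_m\to E+N$ as varifolds.
\end{enumerate}
In particular, no $\Sigma_m$ is flat, and infinitely many of them are distinct up to rigid motions and dilations.
\end{thm}

Thus Question \ref{q} has a negative answer for all $n\ge4$. With curvature decay we obtain the answer in every dimension.

\begin{cor}\label{sharp}
Let $n\ge2$. There is a non-flat, properly embedded minimal hypersurface in $\R^{n+1}$ which is diffeomorphic to $\R^n$ and has Euclidean volume growth and quadratic curvature decay if and only if $n\ge4$.
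\end{cor}

It also follows that the estimate of \cite{SS} has no analogue in these dimensions.

\begin{cor}\label{noestimate}
For $n\ge4$, there are properly embedded minimal hypersurfaces of the open unit ball of $\R^{n+1}$ which are diffeomorphic to $\R^n$, pass through the origin, and have uniformly bounded volume, but have arbitrarily large $|A|(0)$.
\end{cor}

\begin{rmk}
We do not decide the case $n=3$ of Question \ref{q} without curvature decay. Our construction needs two rotation planes and one further direction, so it begins in $\R^5$.
\end{rmk}

\subsection{Outline of the proof}
The hypersurfaces $E$ and $N$ meet orthogonally along $\Gamma\cong S^1\times\R^{n-2}$. If $t$ and $a$ are the signed distances to $E$ and $N$, then near $\Gamma$ our hypersurface resembles
\begin{equation}\label{model}
at=\varepsilon\operatorname{Re}(we^{-im\theta}),\qquad\theta=\arg z.
\end{equation}
We first build an exact minimal model for \eqref{model} in the product $\Gamma\times\R^2$, by solving a Dirichlet problem over one side of the helicoid $\{\operatorname{Re}(we^{-im\theta})=0\}$ and reflecting. This tower is not explicit, but each half of it carries a positive Jacobi field. We join its four wings to $E$ and $N$, and correct the mean curvature by a fixed point argument. The correction may move the tower by a distance large compared with its period. For this reason we use two unknowns, a slowly varying displacement of $N$ and a small normal graph.

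\subsection{Topology of the examples and related constructions}
For fixed $w\ne0$, equation \eqref{model} describes a Scherk tower with $m$ periods. With $\cos m\theta$ on the right-hand side, these periods would produce handles as in \cite{Ko}. In \eqref{model} the tower advances by one period as $w$ turns once around the origin, and each slice $\{\theta=\text{const}\}$ is a graph. This is why no topology appears.

Desingularization by Scherk towers is due to Kapouleas \cite{Kap}; see Kapouleas-Li \cite{KL} for an orthogonal intersection with a plane of symmetry. Foscolo-Trinca \cite{FT} obtained minimal two-spheres by gluing in a single period of a tower. Higher dimensional Scherk hypersurfaces were constructed by Pacard \cite{Pa} and Choe-Hoppe \cite{CH}, and the reflection argument goes back to Lawson \cite{La}. Weighted circle actions were used by Wang \cite{Wa} to construct minimal Seifert manifolds in $\mathbb S^4$. The ingredients we add are the tower over a helicoid, including its axis, and the linear theory for it.

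\subsection{Organization}
Section 2 describes $E\cup N$ and the symmetries. Section 3 constructs the towers. Section 4 defines the initial hypersurfaces and determines their topology. Section 5 solves the linearized equation, and Section 6 proves the main results. The Appendix contains a lemma on stationary varifolds in a wedge. Throughout, $m$ is large and even, and constants do not depend on $m$.

\section{The singular configuration and its symmetries}
In this section, we construct $N$, invert the Jacobi operators of $N$ and $E$, and choose a conformal metric in which the tower will have constant period.

\subsection{The rotational hypersurface}
Put $r=|(\xi,X_{n+1})|$. The following hypersurface is classical (see \cite{Ma} and the references there). We include the short proof.

\begin{lem}\label{profile}
There is a smooth even function $F$, with $F(0)=1$ and $F'>0$ on $(0,\infty)$, such that $N=\{|z|=F(r)\}$ is minimal. For some $\epsilon>0$, the function $F/r-(n-2)^{-1/2}$ and all its $r\partial_r$-derivatives are $O(r^{-\epsilon})$ as $r\to\infty$.
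\end{lem}
\begin{proof}
The equation is $F''/(1+F'^2)+(n-2)F'/r=1/F$. The usual contraction argument gives a smooth even solution near $0$. Write the profile curve as $(r,|z|)=|X|(\cos\alpha,\sin\alpha)$, with tangent direction $(\cos\beta,\sin\beta)$. Let a dot denote $|X|$ times the arclength derivative. Then
\[
\dot\alpha=\sin(\beta-\alpha),\qquad\dot\beta=\frac{\cos\beta}{\sin\alpha}-(n-2)\frac{\sin\beta}{\cos\alpha},\qquad(\log|X|)^{\displaystyle\cdot}=\cos(\beta-\alpha).
\]
The second equation keeps $\beta$ in $(0,\pi/2)$. The function $I=\sin\alpha\cos^{n-2}\alpha\cos(\beta-\alpha)$ starts at $0$ and satisfies $\dot I=n\sin\alpha\cos^{n-2}\alpha\sin^2(\beta-\alpha)$. So the forward orbit stays in a compact subset of $\{I>0\}$, and it converges to the only equilibrium there, $\tan\alpha=\tan\beta=(n-2)^{-1/2}$. The eigenvalues at this point solve $\mu^2+n\mu+2(n-1)=0$. They have negative real part, so the convergence is exponential.
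\end{proof}

We call a function \emph{antiperiodic} if it changes sign under $z\mapsto e^{i\pi/m}z$. Let $C^{k,1/2}_\beta$ be the usual scale-invariant H\"older space of functions of size $O((1+|X|)^\beta)$, and let $J=\Delta+|A|^2$ be the Euclidean Jacobi operator.

\begin{lem}\label{jacobi}
Let $h\in C^{0,1/2}_{-1}$ be either a function on $N$ invariant under $z\mapsto-z$, or an antiperiodic function on $E$. Then $Ju=h$ has a solution, depending linearly on $h$, with $\|u\|_{C^{2,1/2}_1}\le C\|h\|_{C^{0,1/2}_{-1}}$.
\end{lem}
\begin{proof}
We use the following theorem of Lockhart-McOwen \cite{LM} (see \cite{Mar} for H\"older spaces) on the asymptotically conical manifold $N/(z\sim-z)$. If $\beta$ is not the real part of an indicial root, then $J:C^{2,1/2}_\beta\to C^{0,1/2}_{\beta-2}$ is Fredholm, and its image is the annihilator of the kernel of $J$ in $C^{2,1/2}_{2-n-\beta}$.

For frequency $j\ge0$ on $S^1$ and degree $l$ on $S^{n-2}$, the indicial roots solve
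\[
\beta(\beta+n-2)=(n-1)\Big(j^2+\frac{l(l+n-3)}{n-2}-1\Big).
\]
So $\beta=1$ occurs only for $j=l=1$, which is excluded because $j$ is even on the quotient.

It remains to show that a Jacobi field of size $O(|X|^{1-n})$ vanishes. Let $u(r)$ be the radial factor of one of its $(j,l)$-components. If $j=l=0$, both roots have real part greater than $2-n$, so $u=0$. Otherwise we compare $u$ with the radial factor $u_0$ of a translation field. We take $u_0=(1+F'^2)^{-1/2}$ if $j\ge1$, and $u_0=F'(1+F'^2)^{-1/2}$ if $j=0$. These belong to the modes $(1,0)$ and $(0,1)$. The quotient $\varrho=u/u_0$ is smooth at $0$ and satisfies $(c_1\varrho')'=c_2\varrho$, where $c_1(0)=0$, and $c_1>0$, $c_2\ge0$ for $r>0$. Hence $\varrho^2$ is nondecreasing. It tends to $0$ at infinity, so $u=0$.

On $E$, let $\Phi$ be the fundamental solution of $\Delta$, and let $\Pi$ be the alternating average over the $2m$ rotations of $z$ by multiples of $\pi/m$. Put $u(X)=\int\Pi_X\Phi(X-Y)h(Y)\,dY$. Since $\Pi$ annihilates affine functions, the kernel is $O(|X|^2|Y|^{-n})$ for $|Y|\ge2|X|$. Therefore $|u|\le C(1+|X|)\|h\|$ and $\Delta u=\Pi h=h$. Schauder estimates complete the proof.
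\end{proof}

\subsection{The conformal metric}
Fix a smooth positive $O(2)\times O(n-1)$-invariant function $\lambda$ on $\R^{n+1}$ which equals $|z|$ on $\{|z|\ge F(r)/2\}$, is comparable to $1+|X|$, and satisfies $|\nabla^k\lambda|\le C_k(1+|X|)^{1-k}$. Put
\[
\bar g=\lambda^{-2}g_{\mathrm{Eucl}},\qquad g=m^2\bar g,\qquad\varphi=n\log\lambda.
\]
The metric $\bar g$ has bounded geometry. In this metric $d\varphi$ and the second fundamental forms of $E$, $N$ and $\Gamma=E\cap N$ are bounded with all derivatives. These submanifolds have uniform tubular neighborhoods, and $E\cup N$ lies within bounded distance of $\Gamma$.

From now on we measure with $g$. A hypersurface with unit normal $\nu$ is minimal in the Euclidean metric exactly when
\[
\bH:=H-\nu(\varphi)=0,\qquad\text{where }H=-\operatorname{div}\nu.
\]
In the coordinates $x=(\theta,\xi)$, the induced metric $g_\Gamma$ is the product of a circle with arclength $s=m\theta$ and a metric on $\R^{n-2}$. Its curvature is $O(m^{-2})$.

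Let $a$ be the signed distance to $N$, positive where $|z|>F$. On $N$, let $t$ be the signed distance to $\Gamma$, and extend it constantly along the geodesics normal to $N$. This gives Fermi coordinates $(x,a,t)\in\Gamma\times\R^2$ on the region $d:=\max(|a|,|t|)<cm$. There $N=\{a=0\}$, $E=\{t=0\}$ and $g(\partial_a,\cdot)=da$. With $g_0=g_\Gamma+da^2+dt^2$, Taylor expansion gives, in every $C^k$,
\begin{equation}\label{metric}
g-g_0=O\Big(\frac{1+d}m\Big),\quad\partial_ag=\frac\kappa m+O\Big(\frac{1+d}{m^2}\Big),\quad d\varphi=O\Big(\frac1m\Big),\quad\nabla d\varphi=O\Big(\frac1{m^2}\Big).
\end{equation}
Here $\kappa$ is the value of $m\partial_ag$ at $a=t=0$, extended independently of $(a,t)$. It is bounded with all derivatives, and it is invariant under $O(2)\times O(n-2)$, $a\mapsto-a$ and $t\mapsto-t$.

\subsection{Screw symmetry}
Let $G_m$ be the group generated by the maps $k_\alpha:(z,w)\mapsto(e^{i\alpha}z,e^{im\alpha}w)$ and $(z,w)\mapsto(\bar z,\bar w)$. For $x=(\theta,w,y)\in\Gamma$ put $x^*=(\theta,-w,y)$, and define
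\[
\iota(x,a,t)=(x^*,a,-t),\qquad\iota'(x,a,t)=(x^*,-a,t).
\]
Both are isometries of $g_0$. The map $\iota$ is also the restriction of the rigid motion $(z,-w,y,-X_{n+1})$. We call a $G_m$-invariant function \emph{odd} or \emph{even} according as $u\circ\iota=-u$ or $u\circ\iota=u$. The map $k_{\pi/m}\circ\iota$ rotates $z$ by $\pi/m$ and reverses $X_{n+1}$. Hence odd functions on $E$ are antiperiodic. An antiperiodic function vanishes somewhere on each $s$-interval of length $\pi$, so on every $\theta$-circle
\begin{equation}\label{anti}
\sup|u|\le\pi^k\sup|\partial_s^ku|\qquad(k\ge1).
\end{equation}

Define the helicoid $K=\{\operatorname{Re}(we^{-is})=0\}\subset\Gamma$, its sides $D^\pm=\{\pm\operatorname{Re}(we^{-is})>0\}$, and $\delta=\operatorname{dist}_\Gamma(\cdot,K)$. Moving in the $s$-direction shows that $\delta\le\pi/2$. With $W=mw/F(|\xi|)$, the defining function $\operatorname{Re}(We^{-is})/\sqrt{1+|W|^2}$ has uniformly bounded derivatives of all orders, and its gradient has length one on $K$. So $K$ has uniformly bounded geometry and a uniform tubular neighborhood. Moreover,
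\begin{equation}\label{fix}
\text{for every $x\in K$ there is $k\in G_m$ with $k(x^*)=x$.}
\end{equation}
Indeed, we may assume $\theta=0$. Then $w$ is imaginary, and we take $k$ to be conjugation. The isometry $x'\mapsto k(x'^*)$ fixes $x$ and exchanges $D^+$ and $D^-$. It follows that $K$ is minimal in $\Gamma$, and that odd functions vanish on $K\times\R\times\{0\}$.

\section{Twisted Scherk towers}
In this section, we construct the model hypersurface in $(\Gamma\times\R^2,g_0)$. We use the coordinates $p=(a+t)/\sqrt2$ and $q=(a-t)/\sqrt2$, in which the quadrant $\{a,t>0\}$ is $\{p>|q|\}$.

\subsection{The Dirichlet problem}
We use two standard facts on minimal graphs in Riemannian products \cite{Sp}. The Dirichlet problem with continuous data is solvable on small geodesic balls. On a ball of radius $r\le1$, the gradient at the center is bounded in terms of the local geometry and the oscillation divided by $r$.

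\begin{lem}\label{dirichlet}
There is a continuous $G_m$-invariant function $U$ on $\overline{D^+}\times\R$ which solves the minimal surface equation in $D^+\times\R$ and equals $|q|$ on $K\times\R$. In the interior, $U>|q|$ and $|\partial_qU|\le1$. On its graph $T_1=\{p=U(x,q)\}$ we have
\begin{equation}\label{trap}
\sinh(|a|/2)\sinh(|t|/2)\le\delta(x).
\end{equation}
\end{lem}
\begin{proof}
Write the part of Scherk's minimal surface $\sinh(a/2)\sinh(t/2)=\sin(\sigma/2)$ with $a,t\ge0$ and $0\le\sigma\le\pi$ as $p=S(\sigma,q)$. Thus
\[
\cosh(S/\sqrt2)=\cosh(q/\sqrt2)+2\sin(\sigma/2).
\]
We have $S(0,q)=|q|$. For $\sigma>0$ we have $|S_q|\le1$, $S_{qq}\ge0$ and $0\le S_\sigma\le C\sigma^{-1/2}$.

Let $\sigma(\delta)=2\delta-\delta^2/4$, so that $1\le\sigma'\le2$ on $[0,\pi/2]$. Put $V=S(\sigma(\delta),q)$ and $\Omega=(1+V_\delta^2+V_q^2)^{1/2}$. The minimal surface equation for $S$ gives
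\[
\partial_\delta\frac{V_\delta}\Omega+\partial_q\frac{V_q}\Omega=\frac{(1-\sigma'^2)S_{qq}+\sigma''(1+S_q^2)S_\sigma}{\Omega^3}\le-\frac{S_\sigma}{2\Omega^3}.
\]
Since $K$ is minimal and $\operatorname{Ric}_\Gamma\ge-Cm^{-2}$, Laplacian comparison gives $\Delta\delta\le Cm^{-2}\delta$ on $D^+$ in the sense of distributions. Also $V_\delta\ge0$ and $\delta\Omega^2\le C$. Regarded as a locally Lipschitz function on $D^+\times\R$, $V$ therefore satisfies weakly
\[
\operatorname{div}\frac{\nabla V}\Omega\le\frac{S_\sigma}{\Omega^3}\Big(-\frac12+\frac C{m^2}\Big)\le0.
\]

So $V$ is a supersolution, while $|q|\le V$ is a subsolution with the same boundary values. Let $U$ be the supremum of all continuous subsolutions below $V$. By Perron's method $U$ is a smooth solution, and it is $G_m$-invariant by definition. The bounds $|q|\le U\le V$ give continuity at the boundary and \eqref{trap}. The strong maximum principle gives $U>\pm q$. Finally, $U(x,q+c)-|c|$ is a solution below $V$ for every $c\in\R$, so it lies below $U$. Hence $|\partial_qU|\le1$.
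\end{proof}

\subsection{Regularity}
The \emph{twisted Scherk tower} is
\[
T=T_1\cup\iota T_1\cup\iota'T_1\cup\iota\iota'T_1.
\]
We call a family of hypersurfaces \emph{uniformly regular} if, in a ball of fixed radius about any of its points, each member is a single graph over its tangent plane with uniform $C^k$ bounds for every $k$.

\begin{prop}\label{tower}
$T$ is a smooth, properly embedded minimal hypersurface, and:
\begin{enumerate}
\item $T$ is uniformly regular, satisfies \eqref{trap}, and $T\cap\{t=0\}=K\times\R\times\{0\}$;
\item for a fixed $d_0$, the set $T\cap\{d\ge d_0\}$ consists of four wings, which are graphs over the corresponding parts of $\{t=0\}$ and $\{a=0\}$ of functions that are $O(e^{-d/2})$ in every $C^k$;
\item $T$ has a unit normal $\nu$ which is preserved by $G_m$ and reversed by $\iota$ and $\iota'$, and whose components satisfy $t\nu_a\ge0$ and $a\nu_t\ge0$.
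\end{enumerate}
\end{prop}
\begin{proof}
The interiors of the four pieces lie in different open quadrants. Let $Z=K\times\{(0,0)\}$.

\emph{Step 1: Away from $Z$.} Fix a small $r>0$. For $|q|\ge r/2$, \eqref{trap} gives $0\le U-|q|\le C(r)\delta$. The interior gradient estimate on balls of radius $\min(\delta,r)/2$ then bounds $|\nabla U|$ on $\{\max(\delta,|q|)\ge r\}$. The equation is uniformly elliptic there and the boundary data are smooth. So $U$ has uniform $C^k$ bounds up to the boundary on such sets \cite{GT}. By \eqref{trap}, the remaining part of $T_1$ lies within distance $C\sqrt r$ of $Z$.

Consider a point $(x,a,0)$ with $x\in K$ and $a>0$. By \eqref{fix}, some $k\circ\iota$ fixes this point and exchanges $T_1$ and $\iota T_1$. Its differential is $-1$ on the two-dimensional normal space of their common boundary. The two conormals are thus opposite. So the union is a $C^{1,1}$ weak solution, and it is smooth with uniform bounds. The other three edges are treated in the same way.

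Distinct pieces are not close to each other elsewhere. Adjacent pieces lie over opposite sides of $K$. Opposite pieces are separated because $U\ge|q|$ and the $C^2$ bound force $U\ge c(r)>0$ on $\{\max(\delta,|q|)\ge r\}$.

\emph{Step 2: Near $Z$.} Let $\mathcal W=\{x\in D^+,\ p>U\}$. The upward normal of $T_1$, extended independently of $p$, is a divergence-free unit vector field. The divergence theorem gives, for every ball $B$ of radius at most one,
\begin{equation}\label{calib}
\mathcal H^n(T_1\cap B)\le\mathcal H^n\big((K\times\{p>|q|\})\cap B\big)+\mathcal H^n(\mathcal W\cap\partial B).
\end{equation}
So $T$ has uniformly bounded area ratios at these scales. Since $\dim Z=n-2$, a cutoff argument shows that $T$ is stationary across $Z$.

Take $r_i\to0$, any large $m_i$, and points $P_i\in Z$, and rescale about $P_i$ by $r_i^{-1}$. Along a subsequence $D^+$ converges to a half-space $\{x_1>0\}$. In $\{x_1>0\}$, the pieces $T_1$ converge to a stationary integral varifold supported in $\{p\ge|q|\}$. This varifold vanishes by Lemma \ref{wedge}. By the monotonicity formula, $\delta=o(r_i)$ on $T_1\cap B_{2r_i}(P_i)$. The same then holds on $\mathcal W\cap B_{2r_i}(P_i)$, because decreasing $p$ moves a point of this set to $T_1$ without leaving the ball.

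By \eqref{calib}, the area ratio of $T_1$ in $B_{r_i}(P_i)$ is at most $1/4+o(1)$. So that of $T$ is at most $1+o(1)$. Allard's theorem \cite{All} therefore applies at a fixed scale about every point of $Z$. This proves (1).

\emph{Step 3.} By (1) and \eqref{trap}, the wings are graphs with small gradient for large $d$. Schauder estimates then give (2). On $T_1$ we take the upward normal. Its components $\nu_a$ and $\nu_t$ are positive multiples of $1-\partial_qU\ge0$ and $1+\partial_qU\ge0$. We extend it so that $\iota$ and $\iota'$ reverse it. The normals agree along the edges by Step 1, and (3) follows.
\end{proof}

\subsection{The positive Jacobi field}
Let $L_T=\Delta+|A|^2+\operatorname{Ric}(\nu,\nu)$ and $\psi=\nu_a$. The functions $a$ and $t$ are harmonic on $T$, and $L_T\psi=0$.

\begin{lem}\label{limit}
Let $m_i\to\infty$, and let $P_i$ be points of the corresponding towers with $t(P_i)\ge0$ and $d(P_i)$ bounded. A subsequence of the pointed towers converges smoothly to a minimal hypersurface $T_\infty\subset\R^{n-1}\times\R^2$ with a point $P$. If $t(P)>0$, then $\psi(P)>0$. If $t(P)=0$, then at $P$
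\[
\psi=0,\qquad\nabla\psi\cdot\nabla a=0,\qquad\nabla\psi\cdot\nabla t>0.
\]
\end{lem}
\begin{proof}
Convergence follows from uniform regularity, and $K$ converges to a smooth hypersurface $K_\infty$. The limit of $U$ is again strictly greater than $|q|$ in the interior, by the maximum principle. Hence $T_\infty\cap\{t=0\}=K_\infty\times\R\times\{0\}$.

On $\{t>0\}$ we have $\psi\ge0$ and $\Delta\psi=-|A|^2\psi$. If $\psi$ vanished at a point there, it would vanish on a component. That component would contain a whole line in the $a$-direction, contrary to \eqref{trap}. Along $\{t=0\}$ the vector $\partial_a$ is tangent to this set, which gives $\psi=0$ and $\nabla\psi\cdot\nabla a=0$. The harmonic function $t$ changes sign across its zero set. Hopf's lemma, applied to $t$ and $\psi$ on the side $\{t>0\}$, gives the last inequality.
\end{proof}

Since $|\nabla\psi|\le|A|$, it follows that for large $m$
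\begin{equation}\label{curv}
|A|\ge c>0\quad\text{on }Z.
\end{equation}

\section{The initial hypersurfaces}
In this section, we attach the tower to $E\cup N$ and set up the equation to be solved. We fix
\[
\gamma=\tfrac9{10},\qquad\rho=m^{1-\gamma}=m^{1/10},\qquad R=(\log m)^2.
\]
Place $T$ in $\R^{n+1}$ by the Fermi coordinates. Multiply the graph functions of its wings by a cutoff function of $d$ which passes from $1$ to $0$ on $[R,2R]$, and continue the wings by $E$ and $N$. This defines a properly embedded, uniformly regular hypersurface $M$, invariant under $G_m$ and $\iota$.

On the parts of $M$ lying in $E$ or $N$, we extend $d$ as the intrinsic distance to $\Gamma$, so that $d\le Cm$. On the parts lying in $N$ we have $\nu=\operatorname{sgn}(t)\partial_a$. We identify $M\cap\{d<4\rho\}$ with $T\cap\{d<4\rho\}$ through the graph parametrizations.

\subsection{Topology}
\begin{prop}\label{top}
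$M$ is diffeomorphic to $\R^n$.
\end{prop}
\begin{proof}
Let $M_0=E\cap\{|z|\le F,\ d\ge2R\}$. It is obtained from $E\cap\{|z|\le F\}$ by removing a collar, so it is diffeomorphic to $D^2\times\R^{n-2}$. The closure $M_1$ of $M\setminus M_0$ does not meet $\{z=0\}$. Hence $(\alpha,P)\mapsto k_\alpha P$ is a diffeomorphism $S^1\times M'\to M_1$, where $M'=M_1\cap\{\theta=0\}$.

We claim that $M'$ is homeomorphic to a closed half-space. Since $T_1$ is a graph over $\overline{D^+}\times\R$, the map $(x,a,t)\mapsto(x,||a|-|t||)$ is a homeomorphism from each of the four sets $T\cap\{\pm a\ge|t|\}$ and $T\cap\{\pm t\ge|a|\}$ onto $\Gamma\times[0,\infty)$. At $\theta=0$, the two halves of $N$ and the outer part of $E$ are half-spaces. So cutting $M'$ along $|a|=|t|$ produces three copies of $\R^{n-2}\times[0,\infty)$ and one copy of $\R^{n-2}\times[0,1]$.

At $\theta=0$ we have $D^\pm=\{\pm\operatorname{Re}w>0\}$. The four pieces are therefore glued cyclically by the identity in $\xi$, alternately along $\{\operatorname{Re}w\ge0\}\times\{0\}$ and $\{\operatorname{Re}w\le0\}\times\{0\}$. Thus $M'$ is the product of $\R^{n-3}$ with a surface made of three half-planes and one strip, arranged cyclically around a point. This surface is a closed half-plane, which proves the claim.

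Every homeomorphism of the boundary of a half-space extends as a product. So $M_1$ is homeomorphic, relative to its boundary, to $\partial M_0\times[0,\infty)$. Hence $M$ is homeomorphic to the interior of $M_0$, which is $\R^n$. For $n\ge5$, the smooth structure on $\R^n$ is unique \cite{St}. For $n=4$, the three-manifold $M'$ is diffeomorphic to a half-space, because homeomorphic three-manifolds are diffeomorphic \cite{Mo,Mu}. The collar argument then gives a diffeomorphism.
\end{proof}

\subsection{The equation}
For functions and tensors on $M$, $T$, $E$ or $N$, put
\[
\|u\|_k=\sup_P\,(1+d(P))^\gamma\|u\|_{C^{k,1/2}(B_1(P))}.
\]
Let $\bH_M$ be the value of $\bH$ on $M$. By \eqref{metric}, it is $O(1/m)$ on $\{d\le d_0+1\}$. On a wing, compare the operator $\bH$ of $(g,\varphi)$ with the operator $H$ of $g_0$. Both vanish on the zero graph, and their coefficients differ by $O((1+d)/m)$. So $\bH_M=O((1+d)e^{-d/2}/m)$ for $d\le R$. It is $O(e^{-R/2})$ for $R\le d\le2R$, and zero beyond. The same bounds hold for derivatives, so
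\begin{equation}\label{error}
\|\bH_M\|_2\le C/m.
\end{equation}

Our unknowns are an even function $v$ on $N$ and an odd function $f$ on $M$, with the norm
\[
\|(v,f)\|=m^{-1}\sup|v|+\sup|\nabla v|+\|\nabla^2v\|_0+\|f\|_2.
\]
Extend $v$ constantly along the geodesics normal to $N$. Put $\hat v=\chi(a/m)v$, where $\chi$ is a fixed cutoff function with small support which equals $1$ near $0$. For $P\in M$, let $X_{v,f}(P)$ be obtained from $\exp_P(f(P)\nu(P))$ by adding $\hat v(P)$ to its $a$-coordinate. Let $\cM(v,f)$ be the value of $\bH$ for the immersion $X_{v,f}$. It is an odd function on $M$, and we write
\[
\cM(v,f)=\bH_M+\cM'(v,f)+Q(v,f),
\]
where $\cM'$ is the derivative at $(0,0)$.

\begin{lem}\label{quad}
If $\mathbf u_1$ and $\mathbf u_2$ are pairs of norm at most a small constant, then
\[
\|Q(\mathbf u_1)-Q(\mathbf u_2)\|_0\le CR\,(\|\mathbf u_1\|+\|\mathbf u_2\|)\,\|\mathbf u_1-\mathbf u_2\|.
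\]
\end{lem}
\begin{proof}
The coefficients of $g$ and $d\varphi$ are uniformly smooth as functions of $a/m$. Hence $\cM(v,f)(P)$ is a uniformly smooth function of $P$ and of
\[
j_f=(f,\nabla f,\nabla^2f),\qquad j_v=(\hat v/m,\nabla\hat v,\nabla^2\hat v).
\]
The $C^{0,1/2}$ norms of $j_f$ and $j_v$ on unit balls are at most $C\|(v,f)\|$. This gives the estimate on $\{d\le3R\}$, where the weight is at most $CR$.

On the part of $M$ lying in $E$, the map $X_{v,0}$ takes values in $E$. So $\cM$ vanishes there when $j_f=0$. Every term of $Q$ thus contains a factor $j_f$, which carries the weight.

On the part lying in $N$, the image is the normal graph of $u=v+\operatorname{sgn}(t)f$. Rescaling from $\bar g$ shows that
\[
\pm\cM=\mathcal A(P,u/m,\nabla u)\cdot\nabla^2u+m^{-1}\mathcal B(P,u/m,\nabla u)
\]
with uniformly smooth $\mathcal A$ and $\mathcal B$. In the first term $\nabla^2u$ carries the weight. In the second we use $m^{-1}\le C(1+d)^{-\gamma}$.
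\end{proof}

\section{The linearized equation}
In this section, we construct a right inverse of $\cM'$. We solve on the tower and on the wings separately, and then combine the solutions.

\subsection{The equation on the tower}
\begin{lem}\label{lintower}
For every odd $h$ on $T\cap\{d<4\rho\}$ with $\|h\|_0<\infty$, there is an odd solution of $L_Tu=h$, depending linearly on $h$, with $|u|\le C\rho^{2-\gamma}\|h\|_0$. If $h\circ\iota'=-h$, then $u\circ\iota'=-u$.
\end{lem}
\begin{proof}
We first construct a function $B$ on $T_+=T\cap\{t\ge0,\ d\le4\rho\}$ such that
\begin{equation}\label{barrier}
c\le B\le C\rho^{2-\gamma},\qquad L_TB\le-\tfrac12(1+d)^{-\gamma}.
\end{equation}

Define $b$ by $b''(r)=-(1+r)^{-\gamma}-\rho^{1-\gamma}e^{-r/2}$ and $b(0)=b'(4\rho)=0$. Then $0\le b'\le C\rho^{1-\gamma}$ on $[0,4\rho]$. On the wings $d$ is harmonic, $|\nabla d|\to1$, and the potential of $L_T$ is $O(e^{-d})$. So there is a fixed $d_1>d_0+1$ such that $L_T(2b(d))\le-(1+d)^{-\gamma}$ for $d\ge d_1$. Cutting off $2b(d)$ on $\{d_1-1\le d\le d_1\}$ gives a function $B_1$ with
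\[
0\le B_1\le C\rho^{2-\gamma},\qquad L_TB_1\le-(1+d)^{-\gamma}+C\rho^{1-\gamma}\mathbf 1_{\{d\le d_1\}}.
\]

Next put $\omega=t-a^2+d_1^2+1$, so that $\omega\ge1$ on $T_+\cap\{d\le d_1\}$. For $\Lambda\ge1$, let $\Psi$ vanish on $(-\infty,0]$ and satisfy $\Psi'(r)=e^{-\Lambda/r}$ for $r>0$. Where $\omega>0$ we have
\[
L_T(\psi\Psi(\omega))=\Psi'(\omega)\,\mathcal I,\qquad\mathcal I=\Lambda\omega^{-2}\psi|\nabla\omega|^2+\psi\Delta\omega+2\nabla\psi\cdot\nabla\omega.
\]
Points with $\omega>0$ and $t$ large lie on the wing over $\{a=0\}$. There $\mathcal I\ge\frac12\omega^{-2}-Ce^{-t/2}$. So $\mathcal I\ge0$ on $\{\omega>0,\ t\ge d_2\}$ for a fixed $d_2\ge d_1$.

On $\{\omega>0,\ 0\le t\le d_2\}$, both $d$ and $\omega$ are bounded. We claim that $\mathcal I\ge c>0$ there for some fixed $\Lambda$ and all large $m$. Otherwise, letting $\Lambda$ and $m$ tend to infinity, we find a point $P$ as in Lemma \ref{limit} at which
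\[
\psi|\nabla\omega|^2=0,\qquad\psi\Delta\omega+2\nabla\psi\cdot\nabla\omega\le0.
\]
If $t(P)=0$, the second expression equals $2\nabla\psi\cdot\nabla t>0$, a contradiction. If $t(P)>0$, then $\psi>0$, so $\nabla\omega=0$. Then $\nu$ is parallel to $\partial_t-2a\partial_a$, and $\psi=-2a\nu_t\le0$. This is again a contradiction, and the claim follows.

The function $B_2=\psi\,(5\rho-\Psi(\omega))$ therefore satisfies $0\le B_2\le5\rho$ and $L_TB_2\le-c\mathbf 1_{\{d\le d_1\}}$. So $B=B_1+C'\rho^{1-\gamma}B_2+c'$ satisfies \eqref{barrier} for large $C'$ and small $c'>0$.

Odd functions vanish on $\{t=0\}$. By \eqref{barrier}, $-L_T$ is coercive on the odd $H^1_0$ functions of the invariant domain $T\cap\{d<4\rho,\ |\xi|<j\}$. Let $u_j$ be the odd solution of the Dirichlet problem there. The maximum principle gives $|u_j|\le2\|h\|_0B$ on $T_+$. The Green's functions of $-L_T$ on the halves $\{t>0\}$ of these domains increase with $j$, and their integrals against $(1+d)^{-\gamma}$ are at most $2B$. So $u_j$ converges to a solution $u$ which is linear in $h$. The last assertion holds for each $u_j$ by uniqueness.
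\end{proof}

\subsection{The equation on the wings}
Let $L_M$, $L_E$ and $L_N$ denote the linearizations of $\bH$ under normal variations. Each has the form
\[
\Delta+\nabla\varphi\cdot\nabla+|A|^2+(\operatorname{Ric}-\nabla^2\varphi)(\nu,\nu).
\]

\begin{lem}\label{linwing}
Let $h$ be an odd function on $E$ or an even function on $N$. Suppose that $\|h\|_0\le1$ and $h=0$ on $\{d\le2\rho\}$. Then $L_Eu=h$, respectively $L_Nu=h$, has a solution of the same parity, depending linearly on $h$, such that
\[
m^{-1}|u|+|\nabla u|\le C\rho,\qquad\|\nabla^2u\|_0\le C\log m,
\]
and $|\nabla^ku|\le C_k\rho^{-\gamma}$ on $\{d\le\rho\}$ for every $k\ge2$.
\end{lem}
\begin{proof}
Write $L$ for either operator. Then $m^2Lu=\lambda J(\lambda u)$, so $m^2L$ does not depend on $m$ and has bounded coefficients with respect to $\bar g$. Patch together its Green's functions on small $\bar g$-balls by a partition of unity. This gives a parametrix whose kernel, expressed in the metric $g$, is supported in $\{\operatorname{dist}\le Cm\}$ and has $k$-th derivatives bounded by $C_k\operatorname{dist}^{2-n-k}$. The error kernel has the same support and is uniformly smooth with respect to $\bar g$.

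Apply the parametrix to $h$ and average over the symmetries, to obtain $u_1$. Since $\gamma<1$,
\[
\int_{B_r(P)}|h|\le Cr^n(1+r+d(P))^{-\gamma}\qquad(1\le r\le Cm).
\]
So a dyadic annulus of radius $r$ about $P$ contributes at most $C_kr^{2-k}(1+r+d(P))^{-\gamma}$ to $|\nabla^ku_1|$ near $P$. We sum these bounds and use Schauder estimates for the part of $h$ near $P$. If $d(P)\le\rho$, only radii $r\ge c\rho$ occur. This proves all the stated estimates for $u_1$.

The error $m^2(h-Lu_1)$ is bounded by $C_km^{2-\gamma}$ in every $C^k(\bar g)$. On $E$ it is antiperiodic. On $N$ it is invariant under $k_\pi$, which is $z\mapsto-z$ because $m$ is even. Lemma \ref{jacobi}, elliptic regularity and averaging give $u_2$ with $Lu_2=h-Lu_1$ and $|\nabla^ku_2|\le C_km^{2-\gamma-k}$. We take $u=u_1+u_2$.
\end{proof}

\subsection{A right inverse}
\begin{prop}\label{inverse}
On odd functions, $\cM'$ has a linear right inverse $\mathcal P$ with $\|\mathcal Ph\|\le C\rho^3\|h\|_0$.
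\end{prop}
\begin{proof}
Let $\|h\|_0\le1$. We construct a pair $(v,f_1+f_2+f_3+f_4)$, linear in $h$ and of norm at most $C\rho^3$, whose image under $\cM'$ is $h+o(1)$. Here $o(1)$ refers to $\|\cdot\|_0$ and is uniform in $h$. A Neumann series then gives $\mathcal P$.

We use two cutoff functions of $d$. The function $\eta$ passes from $1$ to $0$ on $[2\rho,3\rho]$, and $\zeta$ passes from $0$ to $1$ on $[3R,4R]$. By \eqref{metric},
\begin{equation}\label{compare}
\|(L_M-L_T)f\|_0\le C\rho\,m^{-1}\|f\|_2\quad\text{if $f$ is supported in }\{d\le3\rho\}.
\end{equation}

\emph{Step 1: The tower.} Let $u$ be the solution given by Lemma \ref{lintower}, and put $f_1=\eta u$. Schauder estimates give $\|f_1\|_2\le C\rho^2$. Near the support of $\nabla\eta$, interior $C^{1,1/2}$ estimates on balls of radius $\rho/2$ give $\nabla u=O(\rho^{1-\gamma})$ in $C^{0,1/2}$. Hence
\[
h_1:=h-L_Tf_1=(1-\eta)h-2\nabla\eta\cdot\nabla u-u\Delta\eta
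\]
vanishes on $\{d\le2\rho\}$ and satisfies $\|h_1\|_0\le C$. Write $h_1=h_E+h_N$, with supports in $E$ and $N$. By \eqref{compare},
\begin{equation}\label{s1}
L_Mf_1=h-h_E-h_N+o(1).
\end{equation}

\emph{Step 2: The hyperplane.} Solve $L_Eu_E=h_E$ by Lemma \ref{linwing}. On all of $E$, the field $\partial_s=m^{-1}\partial_\theta$ satisfies $|\partial_s|\le C$ and $|\nabla\partial_s|\le C/m$. Since $u_E$ is antiperiodic, \eqref{anti} bounds $|u_E|$ by the supremum of $C(|\nabla^2u_E|+m^{-1}|\nabla u_E|)$ over the $\theta$-circle. By interpolation, $\|u_E\|_2\le C\log m$, and $u_E=O(\rho^{-\gamma})$ in $C^3$ on $\{d\le5R\}$. So $f_2=\zeta u_E$ satisfies
\begin{equation}\label{s2}
L_Mf_2=h_E+o(1).
\end{equation}

\emph{Step 3: The slow displacement.} Solve $L_Nv=\operatorname{sgn}(t)h_N$ by Lemma \ref{linwing}. For a vector field $Y$, let $\cD Y$ be the derivative of $\bH$ when $M$ moves with velocity $Y$. Then $\cM'(v,f)=\cD(\hat v\partial_a)+L_Mf$, and
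\begin{equation}\label{DY}
\cD Y=L_M\,g(Y,\nu)+Y^\top(\bH_M).
\end{equation}
In particular, $\cD(\hat v\partial_a)=h_N$ on $\{d\ge2R\}$.

On $\{d\le5R\}$ we have $\hat v=v(x,t)$. There we set $Y_1=-a\nabla^{g_0}v$ and $Y=v\partial_a+Y_1$. The Lie derivatives are
\[
\cL_{v\partial_a}g=2\,da\,dv+v\,\partial_ag,\qquad\cL_{Y_1}g_0=-2\,da\,dv-2a\nabla^2_{g_0}v.
\]
The shear terms cancel. By \eqref{metric} and Lemma \ref{linwing}, we obtain in $C^2$
\[
\cL_Yg=m^{-1}v\kappa+O(R\rho^{-\gamma}),\qquad d(Y\varphi)=O(R\rho/m).
\]

Moving $M$ by the flow of $Y$ has the same effect as pulling back $g$ and $\varphi$. Let $\dot H[k]$ denote the derivative of the mean curvature of a fixed hypersurface when the metric varies in the direction $k$. It is a first order linear operator in $k$. Then $\cD Y$ equals $\dot H[\cL_Yg]-\nu(Y\varphi)$ plus a term bilinear in $d\varphi$ and $\cL_Yg$. Let $h_0=\dot H[\kappa]$, computed for $T$ and $g_0$. Using \eqref{DY} for $Y_1$ together with \eqref{error}, we find that in $C^1$ on $\{d\le5R\}$
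\begin{equation}\label{near}
\cD(v\partial_a)+L_M\,g(Y_1,\nu)=m^{-1}vh_0+O(R\rho^{-\gamma}).
\end{equation}

Put $f_3=(1-\zeta)g(Y_1,\nu)$, so that $\|f_3\|_2\le CR^2\rho$. We check that the cutoff is harmless on $\{2R\le d\le5R\}$. On $N$ we have $Y_1=0$. On $E$ we have $g(Y_1,\nu)=\pm a|\partial_t|\,\partial_tv(x,0)$. Since $v$ is even, $\partial_tv(x,0)$ is antiperiodic. By \eqref{anti} and Lemma \ref{linwing}, it is $O(\rho^{-\gamma})$ in $C^3$. So \eqref{near} remains true with $f_3$ in place of $g(Y_1,\nu)$.

The hypersurfaces $\{a=0\}$ and $\{t=0\}$ are fixed by reflections of $g_0+\varepsilon\kappa$, so they remain minimal for these metrics. Hence $h_0=O(e^{-d/2})$ in every $C^k$, and it is smaller than any power of $m^{-1}$ on $\{d\ge R\}$. We conclude that on all of $M$
\begin{equation}\label{s3}
\cD(\hat v\partial_a)+L_Mf_3=h_N+m^{-1}\hat v\,\eta h_0+o(1).
\end{equation}

\emph{Step 4: The remaining term.} The middle term in \eqref{s3} need not be small, but $h_0$ has an additional symmetry. Both $\iota$ and $\iota'$ preserve $\kappa$ and reverse $\nu$, so $h_0$ changes sign under both. Lemma \ref{lintower} gives a solution of $L_Tu_0=-h_0$ which also changes sign under both, with $\|\eta u_0\|_2\le C\rho^2$. In the graph parametrizations, $u_0$ is therefore antiperiodic on all four wings.

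On $\{\rho\le d\le4\rho\}$, the function $h_0$ and the difference between $L_T$ and the product Laplacian are $O(e^{-\rho/2})$. Interior estimates at scale $\rho$ give $|\partial_s^5u_0|\le C\rho^{-3}$ on $\{3\rho/2\le d\le7\rho/2\}$. By \eqref{anti} and Schauder estimates, $u_0=O(\rho^{-3})$ in $C^{2,1/2}$ near the support of $\nabla\eta$.

Put $f_4=m^{-1}\hat v\,\eta u_0$, so that $\|f_4\|_2\le C\rho^3$. In $L_Tf_4$, the terms containing derivatives of $\hat v$ have norm at most $C\rho^3/m$. The other terms containing derivatives of $\eta$ have norm at most $C\rho^{\gamma-2}$. With \eqref{compare}, this gives
\begin{equation}\label{s4}
L_Mf_4=-m^{-1}\hat v\,\eta h_0+o(1).
\end{equation}
Adding \eqref{s1}, \eqref{s2}, \eqref{s3} and \eqref{s4} completes the proof.
\end{proof}

\section{Minimal hypersurfaces diffeomorphic to $\R^n$}
In this section, we solve the nonlinear equation and deduce the results of the introduction.

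\subsection{Existence}
\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{error}, $\|\bH_M\|_0\le C_0/m$. Consider the map $h\mapsto-\bH_M-Q(\mathcal Ph)$ on odd functions with $\|h\|_0\le2C_0/m$. By Lemma \ref{quad} and Proposition \ref{inverse}, its Lipschitz constant is at most $CR\rho^6/m=CR\rho^{-4}$. For large $m$ it is therefore a contraction of this ball. Its fixed point $h$ gives a pair $(v,f)=\mathcal Ph$ with
\[
\cM(v,f)=0,\qquad\|(v,f)\|\le C\rho^{-7}.
\]

The map $\Phi_v$ which adds $\hat v$ to the $a$-coordinate is a diffeomorphism of $\R^{n+1}$, because $|\nabla\hat v|=o(1)$. It is $C^1$-close to the identity with respect to $\bar g$. The map $\Phi_v^{-1}\circ X_{v,f}$ is uniformly $C^1$-close, with respect to $g$, to the inclusion of $M$. Since $M$ is uniformly regular, this map is a proper embedding. So $\Sigma_m=X_{v,f}(M)$ is a properly embedded minimal hypersurface, and it is smooth by elliptic regularity. It is $G_m$-invariant, and (1) follows from Proposition \ref{top}.

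In every $\bar g$-ball of radius one, the part of $M$ outside $E\cup N$ and the part of $E\cup N$ outside $M$ have $\bar g$-area $O(R/m)$. The map $X_{v,f}$ moves a point $X$ by a Euclidean distance $o(1)(1+|X|)$, and it changes the area element by a factor $1+o(1)$. Hence $\Sigma_m\to E+N$ as varifolds. Moreover, for Euclidean balls centered at the origin and uniformly in $r\ge1$,
\[
\mathcal H^n(\Sigma_m\cap B_r)=\mathcal H^n((E\cup N)\cap B_r)+o(1)\,r^n.
\]
Together with the monotonicity formula, this proves (2) and (4).

The second fundamental form $A_g$ of $X_{v,f}$ depends smoothly on $j_f$ and $j_v$, so it differs from that of $M$ by $o(1)$. Thus it is bounded. By \eqref{curv}, its norm is bounded below on the unbounded set $X_{v,f}(Z)$. The Euclidean second fundamental form has norm $(m/\lambda)(|A_g|+O(1/m))$, which proves (3). The quantity in (3) is invariant under rigid motions and dilations, and the last assertion follows.
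\end{proof}

\subsection{Sharpness and failure of curvature estimates}
\begin{proof}[Proof of Corollaries \ref{sharp} and \ref{noestimate}]
Let $\Sigma\subset\R^{n+1}$ be a properly embedded minimal hypersurface, diffeomorphic to $\R^n$, with Euclidean volume growth and quadratic curvature decay. Every blow-down sequence has a subsequence which converges smoothly away from the origin, with finite multiplicity. By monotonicity, the limit is the cone over a closed embedded minimal hypersurface $\Lambda\subset\mathbb S^n$. So $|X|$ has no critical points on $\Sigma$ outside a compact set. For large $r$, it follows that $\Sigma\cap B_r$ is diffeomorphic to $\R^n$ and that $\Sigma\cap\overline{B_r}$ is contractible.

Take $\Sigma=\Sigma_m$, translated so that the origin is a point of $\Sigma$ with $A\ne0$. The rescalings $r^{-1}(\Sigma\cap B_r)$ with $r\to\infty$ prove Corollary \ref{noestimate}.

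The existence part of Corollary \ref{sharp} is Theorem \ref{main}. Suppose now that $n\le3$. Then $\Sigma\cap\partial B_r$ bounds a compact contractible manifold, so it is a circle or a two-sphere. Along the blow-down sequence it covers $\Lambda$. Since $\Lambda$ is two-sided and $\Sigma$ is embedded, the sheets of the covering are ordered by height. By connectedness there is only one sheet. Hence $\Lambda$ is a great circle or a minimal two-sphere in $\mathbb S^3$, and the latter is an equator by Almgren \cite{Alm}. So $\Theta(\Sigma)=1$, and $\Sigma$ is a hyperplane by the monotonicity formula.
\end{proof}

\appendix
\section{Stationary varifolds in a wedge}
In this appendix, we prove the lemma used in Proposition \ref{tower}. We write the points of $\R^{n+1}$ as $(x_1,x',q,p)$ with $x'\in\R^{n-2}$.

\begin{lem}\label{wedge}
Let $V$ be a stationary integral $n$-varifold in $\{x_1>0\}$ with uniformly bounded area ratios. If $\operatorname{spt}V\subset\{p\ge|q|\}$, then $V=0$.
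\end{lem}
\begin{proof}
Suppose not, and let $\mu\ge0$ be the infimum of $p/x_1$ on the support. Choose points of the support at which $p/x_1\to\mu$. Dilate and translate in $x'$ so that these points have $x_1=1$ and $x'=0$. They stay bounded, because $|q|\le p$.

A subsequence of the rescaled varifolds converges to a stationary varifold $V'$ in $\{x_1>0\}$, supported in $\{p\ge|q|\}\cap\{p\ge\mu x_1\}$. By monotonicity, its support contains a point with $x_1=1$ and $p=\mu$. The maximum principle of Solomon-White \cite{SW} says that if the support of a stationary varifold lies on one side of a connected smooth minimal hypersurface and touches it, then it contains that hypersurface. Hence $\operatorname{spt}V'$ contains $\{p=\mu x_1,\ x_1>0\}$. This contradicts $|q|\le p$.
\end{proof}

\end{document}
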